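\documentclass[10pt]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\dep}{\mathsf{j}}
\newcommand{\gc}{\gamma_c}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
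\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Which regularisations of\\ Gaussian multiplicative chaos converge?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a regularisation of a log-correlated Gaussian field that is local and monotone, and that commutes with translations and with the addition of constants. We prove that its exponential, normalised by a median, converges to the canonical Gaussian multiplicative chaos in the subcritical, critical and supercritical phases. Its centred maximum converges to a Gumbel law shifted by the logarithm of the critical chaos. The regularisation may be nonlinear and may change arbitrarily with the cutoff, and nothing is assumed about its moments or correlations. The key step is a sharp concentration inequality for all monotone, Lipschitz, translation invariant functionals of the field.
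\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A log-correlated Gaussian field $X$ has no pointwise values. Its Gaussian multiplicative chaos (GMC), the measure ``$e^{\gamma X(x)}dx$'', is therefore built by replacing $X$ with a function $X^{(n)}$, exponentiating, normalising and passing to the limit. A basic problem is to decide for which $X^{(n)}$ this procedure converges, and to what. The problem is hardest for $\gamma\ge\gc$, where
\[
\gc=\sqrt{2d},
\]
because the mass is then carried by points at which $X^{(n)}$ is nearly maximal. We first recall the objects involved.

\paragraph{The reference field.}
Let $\bar\K:\R^d\to[0,\infty)$ be smooth, radial, radially non-increasing and supported in $B(0,1/2)$, with $\int\bar\K^2=1$. Then $\K=\bar\K*\bar\K$ is radially non-increasing and supported in $B(0,1)$, and $\K(0)=1$. Let $\bX=(X_t(x))_{t\ge0,\,x\in\R^d}$ be the continuous centred Gaussian field with
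\begin{equation}\label{eq:cov}
\E[X_s(x)X_t(y)]=\int_0^{s\wedge t}\K\bigl(e^r(x-y)\bigr)\,dr ,
\end{equation}
and let $\CF_t=\sigma(X_s:s\le t)$. The limit $X=\lim_t X_t$ exists as a distribution and is called a \emph{$\star$-scale invariant field}. Our results pass from this field to other log-correlated fields, including the planar Gaussian free field (GFF); see Corollary~\ref{co:general}.

\paragraph{The three limits.}
For $0<\gamma<\gc$ and for $\gamma=\gc$, the chaos is defined by the almost sure limits \cite{Kahane,DRSV}
\begin{equation}\label{eq:mu}
\mu_\gamma=\lim_{t\to\infty}e^{\gamma X_t-\gamma^2t/2}dx,\qquad
\mu_{\gc}=\lim_{t\to\infty}(\gc t-X_t)e^{\gc X_t-dt}dx .
\end{equation}
The supercritical chaos needs extra randomness. Given $\bX$, let $(x_i,u_i)_i$ be a Poisson process with intensity
\begin{equation}\label{eq:PPP}
\mu_{\gc}(dx)\otimes\gc e^{-\gc u}du ,
\end{equation}
and set $\mu_\gamma=\sum_i e^{\gamma u_i}\delta_{x_i}$ for $\gamma>\gc$. The fact that \eqref{eq:PPP} does not depend on $\gamma$ is known as \emph{freezing}.

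\paragraph{Known convergence results.}
In the subcritical phase, very general Gaussian approximations lead to $\mu_\gamma$ \cite{Shamov,Berestycki}. At criticality, convergence is known for convolution with a rescaled mollifier, and for Gaussian approximations with comparable covariances \cite{JS,Powell,JSW,Lacoin}. Madaule, Rhodes and Vargas \cite{MRV} proved supercritical convergence for the fields $X_t$. Bertacco and Hairer \cite{BH} described the field near its peaks and allowed $X_t$ to be perturbed by independent fields at the scale of the cutoff. They used this in \cite{BH2} to treat convolution approximations. The corresponding results for the maximum are in \cite{BDZ,Madaule,DRZ,BL16}.

These critical and supercritical results all use precise knowledge of the correlations of $X^{(n)}$ down to the cutoff. Many natural ways of observing the field at a small scale give no such knowledge. Examples are the chaos mass of a small ball and the Liouville quantum gravity (LQG) distance across it, which are nonlinear functions of infinitely many scales. Nonlinear observables have been studied one at a time, as in \cite{GS,BW,Wong}.

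\subsection{Overview of the main results}

We show that none of this quantitative information is needed. Let $X^{(n)}(x)$ be computed from the field near $x$, by a rule that is the same at every point. Suppose that raising the field cannot lower $X^{(n)}$, and that adding a constant to the field adds the same constant to $X^{(n)}$. Then $e^{\gamma X^{(n)}}$, divided by a deterministic constant, converges to $\mu_\gamma$ for every $\gamma>0$ (Theorem~\ref{th:main}). Moreover, the peaks of $X^{(n)}$ converge to the process \eqref{eq:PPP} (Theorem~\ref{th:max}). The statement is reminiscent of the theorem of Barles and Souganidis \cite{BS} on monotone schemes for nonlinear equations, although the proofs are unrelated.

The main difficulty is tightness, since we have no way of computing the size of $\sup X^{(n)}$. We prove instead that \emph{every} monotone, $1$-Lipschitz, translation invariant functional of $X$ has fluctuations of order one, with exponential moments of all orders below $\gc$ (Theorem~\ref{th:conc}). The proof is a short argument about the way in which the Wiener chaos expansion of the functional is distributed over scales.

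The optimal exponent matters. It forces the peaks of any limit point to sit at points where $X_t\approx\gc t$. An invariance argument then identifies the limit.

\begin{remark}
The normalising constants are defined by medians, and we give no formula for them. We also do not describe the shape of the peaks. Both depend on the regularisation. For the fields $X_t$ they are determined in \cite{Madaule,MRV,BH}, and those parts of these papers do not follow from our results.
\end{remark}

\begin{remark}
Several ingredients come from elsewhere. The combination of symmetry and hypercontractivity in Lemma~\ref{lm:rare} goes back to \cite{KKL,Talagrand}, and to \cite{Chatterjee} for Gaussian maxima. On its own it bounds the variance of $\max X_t$ only by $O(\log t)$. The logarithm is removed by Lemma~\ref{lm:prop}, which we believe to be new; its summation by parts resembles the pathwise proofs of Doob's inequalities in \cite{ABPST}. The resampling in Section~\ref{sec:compatible} is the idea of Biskup and Louidor \cite{BL16}, who characterised the critical chaos of the GFF by a different list of properties in \cite{BL20}. Section~\ref{sec:critical} uses size biasing in the manner of \cite{LPP}.
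\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}

We state the convergence theorems in Section~\ref{sub:conv}, the concentration inequality in Section~\ref{sub:conc}, and some applications in Section~\ref{sub:appl}.

\subsection{Convergence of monotone regularisations}\label{sub:conv}

\begin{definition}\label{def:reg}
A \emph{monotone regularisation} is a sequence of measurable maps $\CA_n:\mathcal D'(\R^d)\to[-\infty,\infty]$ with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\CA_n(\phi)$ depends only on the restriction of $\phi$ to $B(0,\eps_n)$, where $\eps_n\to0$.
\item\label{A2} $\CA_n(\phi+c)=\CA_n(\phi)+c$ for all $c\in\R$.
\item\label{A3} $\CA_n(\phi+h)\ge\CA_n(\phi)$ for all continuous $h\ge0$.
\item\label{A4} For each $n$, the function $X^{(n)}(x)=\CA_n\bigl(X(x+\cdot)\bigr)$ is almost surely locally bounded.
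\end{enumerate}
\end{definition}

No uniformity in $n$ is required in \ref{A4}. Convolution with any smooth probability densities $\rho_n$ supported in $B(0,\eps_n)$ is an example, and these need not be rescalings of one function. One may follow it by local maxima, minima, medians or averages, any finite number of times and at any scales, as long as the total range tends to zero. Suprema of $X^{(n)}$ are always understood as essential suprema.

A sequence $M_n$ converges \emph{stably} to $M$ if $(W,M_n)$ converges in law to $(W,M)$ for every random variable $W$ on the original probability space. Here $M$ may live on an extension of that space. Measures carry the vague topology.

\begin{theoremA}\label{th:main}
For every monotone regularisation and every $\gamma>0$, there are constants $b_n$ such that
\[
e^{\gamma(X^{(n)}(x)-b_n)}dx\longrightarrow\mu_\gamma .
\]
The convergence holds in probability if $\gamma\le\gc$, and stably if $\gamma>\gc$. One can choose $b_n$ by requiring that the median of $\mu_\gamma([0,1]^d)$ be a median of the mass of $[0,1]^d$ on the left.
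\end{theoremA}

\begin{theoremA}\label{th:max}
For every monotone regularisation there are constants $b_n$ such that, for all cubes $Q_1,\dots,Q_k$,
\[
\Bigl(\sup_{Q_j}X^{(n)}-b_n\Bigr)_{j\le k}\longrightarrow\Bigl(\max_{i:\,x_i\in Q_j}u_i\Bigr)_{j\le k}
\]
stably, with $(x_i,u_i)$ as in \eqref{eq:PPP}. In particular, for every cube $Q$ and every $u\in\R$,
\[
\P\Bigl(\sup_QX^{(n)}\le b_n+u\Bigr)\longrightarrow\E\exp\bigl(-e^{-\gc u}\mu_{\gc}(Q)\bigr).
\]
\end{theoremA}

\begin{remark}
Neither monotonicity nor translation equivariance can simply be dropped. Let $\rho_\eps$ be a standard mollifier and fix $\eps$. For the signed kernel $\rho_\eps+K(\rho_{\eps/2}-\rho_\eps)$, the maximum and the logarithm of the mass have fluctuations of order $K$ as $K\to\infty$. If instead one evaluates $\rho_\delta*X$ at the point of $\eps\mathbb Z^d$ nearest to $x$, they have fluctuations of order $\sqrt{\log(1/\delta)}$ as $\delta\to0$. In both cases a diagonal sequence violates the conclusions above.
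\end{remark}

\subsection{A sharp concentration inequality}\label{sub:conc}

Let $\T=(\R/\ell\mathbb Z)^d$ with $\ell\ge100$. Formula \eqref{eq:cov} also defines fields on $\T$, for which we keep the same notation. Call a measurable map $f:\mathcal D'(\T)\to[-\infty,\infty]$ \emph{admissible} if it is invariant under translations and
\[
f(\phi)\le f(\phi+h)\le f(\phi)+\max h\qquad\text{for all continuous }h\ge0 .
\]

\begin{theoremA}\label{th:conc}
For every $|\lambda|<\gc$ there is a constant $C=C(\lambda,\K,\ell)$ with the following property. If $f$ is admissible and $F=f(X)$ is almost surely finite, then $F$ is integrable and
\[
\E\,e^{\lambda(F-\E F)}\le C .
\]
\end{theoremA}

The range of $\lambda$ is optimal, because $\mu_{\gc}(\T)$ has infinite mean.

\subsection{Other fields and geometric observables}\label{sub:appl}

Let $Y$ be a random distribution on an open set $O\subseteq\R^d$ of the form $Y=X+R$, where $R$ is a random continuous function. The function $R$ may depend on $X$ in any way. By \cite[Theorem~A]{JSW}, every centred Gaussian field with covariance $-\log|x-y|+g(x,y)$ and $g\in H^{d+\eps}_{\rm loc}$ has such a representation on relatively compact subdomains. This includes the planar GFF. Set $\mu^Y_\gamma=e^{\gamma R}\mu_\gamma$.

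\begin{corollaryA}\label{co:general}
Theorems~\ref{th:main} and~\ref{th:max} hold locally in $O$ for $Y^{(n)}(x)=\CA_n(Y(x+\cdot))$, with the same constants $b_n$, and with $\mu_\gamma^Y$ and $\mu^Y_{\gc}$ in place of $\mu_\gamma$ and $\mu_{\gc}$.
\end{corollaryA}

\begin{corollaryA}\label{co:geom}
Let $V_\eps$ be one of the following functions.
\begin{enumerate}[label=(\roman*)]
\item $V_\eps(x)=\alpha^{-1}\log\mu^Y_\alpha(B(x,\eps))$, where $0<\alpha\le\gc$.
\item $V_\eps(x)=\xi^{-1}\log \mathrm{d}_Y(x,\partial B(x,\eps))$, where $Y$ is a planar GFF, $\mathrm{d}_Y$ is its LQG metric with parameter in $(0,2)$ \cite{DDDF,GM}, and $\xi$ is the exponent in the Weyl scaling of $\mathrm{d}_Y$.
\end{enumerate}
As $\eps\to0$, the conclusions of Corollary~\ref{co:general} hold for $V_\eps$. They also hold for $-V_\eps$, with $-Y$ in place of $Y$.
\end{corollaryA}

Thus the heaviest and lightest balls of radius $\eps$, and the largest and smallest LQG radii of such balls, have limit laws given by the critical chaos. Every non-zero power of these masses and radii converges, after normalisation, to a chaos measure.

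\subsection{Outline}

Section~\ref{sec:prelim} fixes notation and lists the facts about GMC that we use. Theorem~\ref{th:conc} is proved in Section~\ref{sec:conc}. In Section~\ref{sec:compatible} we isolate three properties shared by all limit points and determine the objects that have them. The main results are deduced in Section~\ref{sec:proofs}. One step, the uniqueness of the critical measure, is postponed to Section~\ref{sec:critical}. Two appendices contain Brownian estimates and standard Gaussian facts.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and preliminaries}\label{sec:prelim}

\paragraph{The torus.}
On a cube of side $\ell-1$, the fields $\bX$ on $\T$ and on $\R^d$ have the same law. Our statements are local and $\ell$ is arbitrary, so we work on $\T$ from now on. We write $\bX^s=(X_t-X_s)_{t\ge s}$. This field is independent of $\CF_s$, and its restrictions to sets at distance at least $e^{-s}$ are independent.

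\emph{Dyadic cubes} are the open cubes of the grids of mesh $2^{-k}\ell$. By Fubini's theorem, a stationary random measure almost surely gives no mass to a fixed Lebesgue null set, and a stationary countable set almost surely misses it. Boundaries of cubes can therefore be ignored.

\paragraph{Height functions.}
A \emph{height function} is an upper semicontinuous map $U:\T\to[-\infty,\infty)$. We say that $U_n\to U$ if $\max(he^{U_n})\to\max(he^U)$ for every continuous $h\ge0$. With this topology, height functions form a Polish space in which the sets $\{\max U\le K\}$ are compact \cite{Norberg}. A bounded measurable function is identified with the height function that has the same essential suprema on open sets. If $U_n\to U$ and $U=-\infty$ on the boundary of a cube $Q$, then $\sup_QU_n\to\sup_QU$.

\paragraph{Facts about the chaos.}
Apart from the definitions of the observables in Corollary~\ref{co:geom}, our proofs use only the following results on GMC.

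\begin{lemma}[\cite{Kahane,DRSV}]\label{lm:known}
Almost surely, the limits \eqref{eq:mu} exist and have full support, $e^{\gc X_t-dt}dx\to0$, and
\begin{equation}\label{eq:barrier}
\sup_{t\ge0}\max_{x\in\T}\bigl(X_t(x)-\gc t\bigr)<\infty .
\end{equation}
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concentration of monotone functionals}\label{sec:conc}

This section contains the proof of Theorem~\ref{th:conc}. We first state an $L^2$ estimate, then prove it by means of two lemmas on the chaos expansion, and finally deduce the theorem.

\subsection{Setup}

Let $t_j=j^2$. Call a random variable $G$ \emph{regular} if $G=g(X_{t_T})$ for some integer $T$, where $g$ is translation invariant, non-decreasing, and a smooth bounded function of finitely many Fourier coefficients, with bounded derivatives. Let $\m(x)$ be the gradient of $g$ at $X_{t_T}$, so that the derivative in the direction $h$ is $\int\m h$. Then $\m$ is a stationary, non-negative random function. Put
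\[
|\m|=\int_\T\m(x)\,dx,\qquad \CE=\E\bigl[|\m|^2\bigr].
\]

\begin{proposition}\label{pr:L2}
For every $c_0\in(0,d/2)$ there are $C,t<\infty$ such that every regular $G$ with $\CE\le c_0\E[G^2]$ satisfies
\[
\E[G^2]\le C\,\E\bigl[\E[G\mid\CF_t]^2\bigr].
\]
\end{proposition}

The fields $Y_j=X_{t_j}-X_{t_{j-1}}$ are independent. Write $G=\sum_\bk G_\bk$, where $\bk=(k_1,k_2,\dots)$ and $G_\bk$ is the component of degree $k_j$ in $Y_j$ for every $j$; see Appendix~\ref{ap:gauss}. For a function $\Phi$ of $\bk$, set
\[
\av\Phi=\sum_\bk\Phi(\bk)\,\E[G_\bk^2].
\]
The relevant functions of $\bk$ are the degree per unit scale, its running average, and the \emph{depth}:
\[
n_j=\frac{k_j}{t_j-t_{j-1}},\qquad \bar n_j=\frac{k_1+\dots+k_j}{t_j},\qquad \dep=\max\{j:k_j\ne0\},
\]
with $\max\emptyset=0$. Let $K_j$ be the average of $\K(e^r\cdot)$ over $r\in[t_{j-1},t_j]$. Since $\K$ is radially non-increasing,
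\begin{equation}\label{eq:Kmono}
1\ge K_1\ge K_2\ge\dots\ge0 .
\end{equation}
The gradient of $G$ with respect to $Y_j$ is the same function $\m$ for every $j\le T$. Hence \eqref{eq:malliavin} gives, for $j\le T$ and $k_j\ge1$,
\begin{equation}\label{eq:dirichlet}
n_j\,\E[G_\bk^2]=\iint K_j(x-y)\,\E\bigl[\m(x)_{\bk-e_j}\,\m(y)_{\bk-e_j}\bigr]\,dx\,dy ,
\end{equation}
where $e_j$ is the $j$th unit sequence. In particular, $\av{n_j}\le\CE$ and $\av{\bar n_j}\le\CE$ for all $j$.

\subsection{Two estimates on the chaos expansion}

The first lemma uses translation invariance. It says that components of large depth $j$ have $\bar n_j\ge d/2-o(1)$.

\begin{lemma}\label{lm:rare}
For $c\in(0,d/2)$ there are $C,\kappa>0$, independent of $G$, such that for all $j\ge1$,
\[
\av{\one\{\dep=j,\ \bar n_j\le c\}}\le Ce^{-\kappa j^2}\CE .
\]
\end{lemma}

\begin{proof}
We may assume that $j\le T$. Let $\Pi$ be the projection onto the chaoses of total degree at most $ct_j$, and let
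\[
g_{r,y}=\int\bar\K\bigl(e^r(x-y)\bigr)\m(x)\,dx\ge0 .
\]
On the event in the statement, $k_j\ge1$ and the total degree is at most $ct_j$. By \eqref{eq:dirichlet} and $\K=\bar\K*\bar\K$, the quantity to be bounded is therefore at most
\begin{equation}\label{eq:rare}
\int_{t_{j-1}}^{t_j}\int_\T e^{dr}\,\E\bigl[(\Pi g_{r,y})^2\bigr]\,dy\,dr .
\end{equation}
We have the pathwise bounds
\begin{equation}\label{eq:gbounds}
e^{dr}\int g_{r,y}\,dy\le C|\m|,\qquad e^{dr}\int g_{r,y}^2\,dy\le|\m|^2 .
\end{equation}
Since $c<d/2$, we can choose $q>2$ close to $2$ and $\delta>0$ small so that
\begin{equation}\label{eq:q}
c\log(q-1)<(1-2/q)(d-\delta).
\end{equation}
Let $E_{r,y}=\{g_{r,y}>e^{-\delta r}|\m|\}$. By \eqref{eq:gbounds}, the set of $y$ for which $E_{r,y}$ occurs has volume at most $Ce^{-(d-\delta)r}$. Stationarity then gives $\P(E_{r,y})\le Ce^{-(d-\delta)r}$. Splitting $g_{r,y}$ according to $E_{r,y}$ and using \eqref{eq:hyper}, we get
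\[
\E\bigl[(\Pi g_{r,y})^2\bigr]\le C(q-1)^{ct_j}e^{-(1-2/q)(d-\delta)r}\,\E[g_{r,y}^2]+2e^{-\delta r}\,\E\bigl[|\m|\,g_{r,y}\bigr].
\]
Insert this into \eqref{eq:rare}. The claim follows from \eqref{eq:gbounds}, \eqref{eq:q} and $t_{j-1}/t_j\to1$.
\end{proof}

The second lemma uses monotonicity to carry this information from the depth $\dep$ back to a fixed scale. Let $\varphi(x)=(1+x)e^{-x}$, which decreases from $1$ to $0$ on $[0,\infty)$.

\begin{lemma}\label{lm:prop}
For all $A>0$ and all integers $J\ge1$,
\[
\av{e^{-A\bar n_J}}\le\av{\varphi(A\bar n_{\dep\vee J})}+A\,\CE\sum_{j\ge J}\bigl(e^{A/t_j}-1\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Phi_j=e^{-A\bar n_j}$.

\textbf{Step 1:} Fix $j<T$. Let $P$ be the Ornstein--Uhlenbeck operator acting on $Y_1,\dots,Y_j$ for time $A/(2t_j)$. It multiplies the component $\bk$ by $\Phi_j(\bk)^{1/2}$, and it preserves positivity. Set
\[
I_i=\iint K_i(x-y)\,\E\bigl[P\m(x)\,P\m(y)\bigr]\,dx\,dy .
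\]
Since $P\m\ge0$, the numbers $I_i$ are non-increasing in $i$, by \eqref{eq:Kmono}. By \eqref{eq:dirichlet},
\[
\av{n_i\Phi_j}=e^{-A/t_j}I_i\quad(i\le j),\qquad \av{n_{j+1}\Phi_j}=I_{j+1}.
\]
Together with $\av{n_i\Phi_j}\le\CE$, this gives
\begin{equation}\label{eq:super}
\av{(n_{j+1}-n_i)\Phi_j}\le\bigl(e^{A/t_j}-1\bigr)\CE\qquad(i\le j).
\end{equation}
The inequality is trivial for $j\ge T$, since then $n_{j+1}=0$. By averaging over $i$, it also holds with $\bar n_j$ in place of $n_i$. Consequently the function
\[
\Sigma=(n_{J+1}-\bar n_J)\Phi_J+\sum_{j>J}(n_{j+1}-n_j)\Phi_j
\]
satisfies $\av\Sigma\le\CE\sum_{j\ge J}(e^{A/t_j}-1)$.

\textbf{Step 2:} We bound $\Sigma$ from below for each $\bk$. Since $n_j=0$ for $j>\dep$, summation by parts gives
\[
\Sigma=-\bar n_J\Phi_J+\sum_{j=J+1}^{\dep\vee J}n_j\int_{\bar n_{j-1}}^{\bar n_j}Ae^{-Ax}dx .
\]
The number $\bar n_j$ lies between $\bar n_{j-1}$ and $n_j$. Thus $x\le n_j$ when the integral runs upwards, and $x\ge n_j$ when it runs downwards. In both cases,
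\[
n_j\int_{\bar n_{j-1}}^{\bar n_j}Ae^{-Ax}dx\ge\int_{\bar n_{j-1}}^{\bar n_j}Axe^{-Ax}dx=\frac{\varphi(A\bar n_{j-1})-\varphi(A\bar n_j)}{A}.
\]
The sum telescopes, and we obtain $A\Sigma\ge\Phi_J-\varphi(A\bar n_{\dep\vee J})$. Combining this with Step~1 proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:L2}]
Normalise $\E[G^2]=1$, so that $\av\cdot$ is an expectation, and fix $c\in(c_0,d/2)$. Jensen's inequality gives $\av{e^{-A\bar n_J}}\ge e^{-Ac_0}$. By Lemmas~\ref{lm:rare} and~\ref{lm:prop},
\[
e^{-Ac_0}\le\av{\one\{\dep\le J\}}+\varphi(Ac)+c_0\sum_{j\ge J}\Bigl(Ce^{-\kappa j^2}+A\bigl(e^{A/j^2}-1\bigr)\Bigr).
\]
Since $c>c_0$, we can choose $A$ so that $\varphi(Ac)\le e^{-Ac_0}/3$. We then choose $J$ so that the last term is at most $e^{-Ac_0}/3$. These choices do not depend on $G$. It follows that
\[
\E\bigl[\E[G\mid\CF_{t_J}]^2\bigr]=\av{\one\{\dep\le J\}}\ge e^{-Ac_0}/3 .\qedhere
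\]
\end{proof}

\subsection{Exponential moments}

\begin{proof}[Proof of Theorem~\ref{th:conc}]
\textbf{Step 1:} Suppose first that $F$ is regular, with $|\m|\le1$. Apply Proposition~\ref{pr:L2} to $G=F-\E F$ with $c_0=d/4$. Either $\Var F\le4/d$, or $\Var F\le C\Var\E[F\mid\CF_t]\le Ct$ by \eqref{eq:conc}. Hence $\Var F$ is bounded by a constant.

Now let $0<|\lambda|<\gc$ and $G=\operatorname{sign}(\lambda)e^{\lambda F/2}$. This is again regular, and it satisfies the hypothesis of Proposition~\ref{pr:L2} with $c_0=\lambda^2/4<d/2$. Write $\E[|G|\mid\CF_t]=e^{\lambda F'/2}$, where $F'$ is a $1$-Lipschitz function of $X_t$ for the supremum norm. By \eqref{eq:conc} and Jensen's inequality,
\[
\E[G^2]\le C\,\E e^{\lambda F'}\le C'e^{\lambda\E F'}\le C'(\E|G|)^2 .
\]
The Paley--Zygmund inequality shows that $|G|\ge\E|G|/2$ with probability at least $1/(4C')$. By the variance bound, this event meets $\{|F-\E F|\le K\}$ for a large constant $K$. Therefore $\E|G|\le2e^{(\lambda\E F+|\lambda|K)/2}$, and $\E e^{\lambda F}\le C''e^{\lambda\E F}$.

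\textbf{Step 2:} Let $f$ be admissible and bounded. The map $f_t(\phi)=\E f(\phi+X-X_t)$ is admissible, and $f_t(X_t)=\E[F\mid\CF_t]\to F$ almost surely. On continuous functions, $f_t$ is $1$-Lipschitz for the supremum norm. It is therefore the pointwise limit of the maps $f_t(\rho_N*\cdot)$, where $\rho_N$ is the Fej\'er kernel. These maps are admissible and depend on finitely many Fourier coefficients. Averaging them over the addition of a small stationary Gaussian trigonometric polynomial makes them smooth. Step~1 and bounded convergence now give the result for $f$.

\textbf{Step 3:} In general, apply Step~2 to $F_K=(-K)\vee F\wedge K$. The bounds for $\lambda=\pm1$ show that $\E F_K$ stays within a bounded distance of a median of $F_K$, and these medians are bounded as $K\to\infty$. So $(F_K)$ is uniformly integrable, and Fatou's lemma concludes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
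\section{Compatible measures and freezing}\label{sec:compatible}

We now describe the possible limit points, without reference to the regularisation that produced them. Section~\ref{sub:resample} contains the definition and the resampling used throughout. Sections~\ref{sub:diffuse} and~\ref{sub:freezing} treat measures without atoms and height functions respectively.

\subsection{Definition and a resampling property}\label{sub:resample}

\begin{definition}
Let $M$ be a random finite measure on $\T$, defined jointly with $\bX$. Let $\gamma>0$ and write $M^s=e^{-\gamma X_s}M$. We call $M$ \emph{$\gamma$-compatible} if the following hold for every $s\ge0$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The law of $(\bX,M)$ is translation invariant.
\item\label{C2} The pair $(\bX^s,M^s)$ is independent of $\CF_s$.
\item\label{C3} The restrictions of $(\bX^s,M^s)$ to open sets at distance greater than $e^{-s}$ are independent.
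\end{enumerate}
A random height function $U$ is \emph{compatible} if the same holds with $U^s=U-X_s$ in place of $M^s$.
\end{definition}

\begin{lemma}\label{lm:indep}
Let $M$ be $\gamma$-compatible. Given $\CF_\infty$, its restrictions to disjoint open sets are independent. For an open set $O$, the conditional law of $M^s|_O$ given $\CF_\infty$ is a measurable function of $\bX^s|_O$. The same statements hold for compatible height functions.
\end{lemma}

\begin{proof}
For $t\ge s$ we have $M^s=e^{\gamma(X_t-X_s)}M^t$, and $M^t$ is independent of $\CF_t$. So the conditional law of $M^s|_O$ given $\CF_t$ is a function of $(X_t-X_s)|_O$. Moreover, restrictions of $M$ to sets at mutual distances greater than $e^{-t}$ are independent given $\CF_t$. Let $t\to\infty$ and use martingale convergence. Disjoint open sets can be exhausted by open sets at positive distance.
\end{proof}

Let $\bX'$ be a copy of $\bX$, independent of everything else, and let $0<A<t$. Define $\tilde\bX$ by $\tilde\bX^t=\bX^t$ and
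\[
\tilde X_s=\sqrt{1-A/t}\,X_s+\sqrt{A/t}\,X'_s\qquad(s\le t).
\]
Put $\tilde M=e^{\gamma\tilde X_t}M^t$ and $\tilde U=U^t+\tilde X_t$. By \ref{C2}, $(\tilde\bX,\tilde M)$ has the law of $(\bX,M)$, and $(\tilde\bX,\tilde U)$ has the law of $(\bX,U)$. The pair $(U,\tilde U)$ is exchangeable, because $(X_t,\tilde X_t)$ is. We have
\begin{equation}\label{eq:resample}
\tilde X_t-X_t=-\kappa_t\frac{X_t}{t}+\sqrt A\,N_t,\qquad N_t=\frac{X'_t}{\sqrt t},
\end{equation}
where $\kappa_t=t(1-\sqrt{1-A/t})\to A/2$ as $t\to\infty$. The variables $N_t(x)$ are standard Gaussian, and their correlation at two distinct points tends to zero.

\subsection{Measures without atoms}\label{sub:diffuse}

\begin{lemma}\label{lm:diffuse}
Let $Z$ be $\gamma$-compatible and almost surely without atoms.
\begin{enumerate}[label=(\roman*)]
\item $Z$ is $\CF_\infty$-measurable.
\item For $0<\theta<\gamma$, one has $Z(\{X_t\le\theta t\})\to0$ in probability.
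\item If $\gamma>\gc$, then $Z=0$.
\item If $\gamma<\gc$ and $\E Z(\T)<\infty$, then $Z=c\mu_\gamma$ for a constant $c\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A random measure with independent increments and no atoms is deterministic \cite{Kingman}. Lemma~\ref{lm:indep} therefore gives (i).

For (ii), let $S=\{X_t\le\theta t\}$ and fix $A$. Given $(\bX,Z)$, the integral $\int_Se^{\gamma\sqrt AN_t}dZ$ has mean $e^{\gamma^2A/2}Z(S)$. Its conditional variance tends to zero, because $Z\otimes Z$ does not charge the diagonal. By \eqref{eq:resample},
\[
\tilde Z(\T)\ge e^{A\gamma(\gamma-\theta)/2}Z(S)-o(1)
\]
in probability. The law of $\tilde Z(\T)$ depends neither on $t$ nor on $A$. Since $A$ is arbitrary, (ii) follows.

Part (iii) follows from (ii) with $\theta\in(\gc,\gamma)$, since then $S=\T$ for large $t$ by \eqref{eq:barrier}.

For (iv), properties \ref{C1} and \ref{C2} give $\E[Z\mid\CF_t]=ce^{\gamma X_t-\gamma^2t/2}dx$ with $c=\E Z(\T)/|\T|$. Let $t\to\infty$ and use (i).
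\end{proof}

At criticality there is no first moment to work with. The following substitute for (iv) is proved in Section~\ref{sec:critical}.

\begin{proposition}\label{pr:critical}
If $Z$ is $\gc$-compatible and almost surely without atoms, then $Z=c\mu_{\gc}$ for a constant $c\ge0$.
\end{proposition}

\subsection{Height functions}\label{sub:freezing}

\begin{proposition}\label{pr:freezing}
Let $U$ be a compatible height function such that $\E e^{\lambda\max U}<\infty$ for all $\lambda\in(0,\gc)$. Then there is a constant $c\ge0$ such that, given $\CF_\infty$,
\[
\eta=\sum_{x:\,U(x)>-\infty}\delta_{(x,U(x))}
\]
is a Poisson process with intensity $c\,\mu_{\gc}(dx)\otimes\gc e^{-\gc u}du$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{There are finitely many points above each level.}
Let $p$ be the probability that $\{U\ge v\}$ is infinite. On this event, select $k$ distinct points of that set in a measurable way. Apply \eqref{eq:resample} with $A=1$ at these points, use \eqref{eq:barrier}, and let $t\to\infty$. This gives
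\[
\P(\max U>w)\ge p\,\P\Bigl(\max_{i\le k}\mathcal N_i>w-v+\gc\Bigr),
\]
where the $\mathcal N_i$ are independent standard Gaussian variables. Letting $k\to\infty$ and then $w\to\infty$ yields $p=0$. We can therefore list the points of $\eta$ as $(x_i,u_i)$ in order of decreasing height. The list may be finite, and statements about the $i$th point refer to the event that it exists.

\textbf{Step 2:} \emph{For each $i$, $X_t(x_i)/t\to\gc$ in probability.}
The upper bound is \eqref{eq:barrier}. Let $0<\theta<\lambda<\gc$. Integrating out $N_t$ in \eqref{eq:resample}, we find
\[
\E e^{\lambda\max U}\ge\E e^{\lambda\tilde U(x_i)}\ge e^{\lambda^2A/2-\lambda\kappa_t\theta}\,\E\bigl[e^{\lambda u_i}\one\{X_t(x_i)\le\theta t\}\bigr].
\]
The upper limit in $t$ of the last expectation is thus at most $Ce^{-A\lambda(\lambda-\theta)/2}$. Since $A$ is arbitrary, it vanishes.

\textbf{Step 3:} \emph{Invariance.}
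Take $A=1$. By Step~2, the variables $\tilde U(x_i)$ converge in law to $u_i-\gc/2+\mathcal N_i$. This holds jointly in $i$ and jointly with $(\bX,U)$, where the $\mathcal N_i$ are independent of $(\bX,U)$. No points arrive from $-\infty$ in this limit. Indeed, by exchangeability,
\[
\P\bigl(\exists x:\ \tilde U(x)>v,\ U(x)<v-K\bigr)=\P\bigl(\exists x:\ U(x)>v,\ \tilde U(x)<v-K\bigr),
\]
and the right-hand side tends to zero as $t\to\infty$ and then $K\to\infty$, by Steps~1 and~2. Also, $\tilde\bX\to\bX$ locally uniformly. Hence
\begin{equation}\label{eq:inv}
(\bX,\eta)\quad\text{has the same law as}\quad\Bigl(\bX,\ \sum_i\delta_{(x_i,\,u_i-\gc/2+\mathcal N_i)}\Bigr).
\end{equation}

\textbf{Step 4:} \emph{The intensity.}
Let $\Lambda=\E[\eta\mid\CF_\infty]$. Consider the number of dyadic cubes of generation $k$ in which $U$ exceeds $v$. It increases with $k$ to the finite variable $\eta(\T\times(v,\infty))$. By Lemma~\ref{lm:indep} it is conditionally a sum of independent Bernoulli variables, so its conditional variance is at most its conditional mean. By Chebyshev's inequality these means cannot tend to infinity. Hence $\Lambda(\T\times(v,\infty))<\infty$ almost surely.

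By \eqref{eq:inv}, for each dyadic cube $Q$ the measure $\Lambda(Q\times\cdot)$ is invariant under convolution with the Gaussian law of mean $-\gc/2$ and variance $1$. By the Choquet--Deny theorem \cite{Deny}, a non-negative Radon measure with this property is a non-negative combination of $du$ and $e^{-\gc u}du$. The first term is excluded by finiteness at $+\infty$. Therefore
\[
\Lambda=Z\otimes\gc e^{-\gc u}du
\]
for a finite $\CF_\infty$-measurable measure $Z$. Since $\Lambda(\{x\}\times\R)\le1$ for every $x$, the measure $Z$ has no atoms.

The pair $(\bX,Z)$ is stationary. The points of $U^s$ have conditional intensity $e^{-\gc X_s}Z\otimes\gc e^{-\gc u}du$. By Lemma~\ref{lm:indep}, the restriction of $e^{-\gc X_s}Z$ to an open set $O$ is thus a function of $\bX^s|_O$. So $Z$ is $\gc$-compatible, and Proposition~\ref{pr:critical} gives $Z=c\mu_{\gc}$.

\textbf{Step 5:} \emph{The Poisson property.}
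Let $h\ge0$ be continuous with compact support in $\T\times\R$. For the dyadic cubes $Q$ of generation $k$, let $p_Q=\E[1-e^{-\eta(h\one_Q)}\mid\CF_\infty]$. By Lemma~\ref{lm:indep},
\[
\E\bigl[e^{-\eta(h)}\mid\CF_\infty\bigr]=\prod_Q(1-p_Q).
\]
As $k\to\infty$ we have $\max_Qp_Q\to0$, because $Z$ has no atoms. The points of $\eta$ have distinct locations, so $\sum_Qp_Q\to\Lambda(1-e^{-h})$ by dominated convergence. The product therefore equals $\exp(-\Lambda(1-e^{-h}))$, which is the Laplace functional of the Poisson process.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the convergence theorems}\label{sec:proofs}

Properties \ref{A1}--\ref{A3} imply that, for every continuous $h$,
\begin{equation}\label{eq:consistent}
\CA_n(\phi)+\inf_{B(0,\eps_n)}h\le\CA_n(\phi+h)\le\CA_n(\phi)+\sup_{B(0,\eps_n)}h .
\end{equation}
We may assume that $\eps_n<1$, and we view distributions on $\T$ as periodic distributions on $\R^d$.

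\begin{proof}[Proof of Theorem~\ref{th:main}]
\textbf{Step 1:} The functional
\[
f_n(\phi)=\frac1\gamma\log\int_\T\exp\bigl(\gamma\CA_n(\phi(x+\cdot))\bigr)\,dx
\]
is admissible by \eqref{eq:consistent}, and $f_n(X)$ is finite by \ref{A4}. Let $b'_n=\E f_n(X)$ and $M_n=e^{\gamma(X^{(n)}-b'_n)}dx$. Theorem~\ref{th:conc} gives
\begin{equation}\label{eq:moments}
\sup_n\E\bigl[M_n(\T)^{\lambda/\gamma}\bigr]<\infty\qquad(|\lambda|<\gc).
\end{equation}
Hence every subsequence has a further subsequence along which $(\bX,M_n)$ converges in law to some $(\bX,M)$. The bounds \eqref{eq:moments} pass to $M$. In particular, $M\ne0$ almost surely.

\textbf{Step 2:} The measure $M$ is $\gamma$-compatible. Property \ref{C1} is inherited from $M_n$. For fixed $s$, define $M_{n,s}$ like $M_n$, with the same $b'_n$ but with $X-X_s$ in place of $X$. By \eqref{eq:consistent}, the density of $M_{n,s}$ with respect to $e^{-\gamma X_s}M_n$ tends to $1$ uniformly, almost surely. So $(\bX,M_{n,s})$ converges in law to $(\bX,M^s)$. The restriction of $M_{n,s}$ to a set is a function of the restriction of $\bX^s$ to the $\eps_n$-neighbourhood of that set. Independence is preserved under convergence in law, which gives \ref{C2} and \ref{C3}.

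\textbf{Step 3:} The non-atomic part $Z$ of $M$ is again $\gamma$-compatible, and $U(x)=\gamma^{-1}\log M(\{x\})$ is a compatible height function. By \eqref{eq:moments}, Proposition~\ref{pr:freezing} applies to $U$. Let $c$ be the constant that it provides.

If $\gamma>\gc$, then $Z=0$ by Lemma~\ref{lm:diffuse}. Hence $c>0$, and $(\bX,M)$ has the law of $(\bX,c^{\gamma/\gc}\mu_\gamma)$.

If $\gamma\le\gc$, then $\int_{-\infty}^0e^{(\gamma-\gc)u}du=\infty$, so $c>0$ would make the total mass of the atoms infinite. Thus $M=Z$. For $\gamma<\gc$, we have $\E M(\T)<\infty$ by \eqref{eq:moments}, and Lemma~\ref{lm:diffuse} shows that $M$ is a constant multiple of $\mu_\gamma$. For $\gamma=\gc$, the same follows from Proposition~\ref{pr:critical}.

\textbf{Step 4:} In all cases, $(\bX,M)$ has the law of $(\bX,c'\mu_\gamma)$ for some $c'>0$. The spatial mean of $X_1$ is a non-degenerate Gaussian variable, independent of the rest of $X_1$ and of $\bX^1$. So $\mu_\gamma([0,1]^d)$ has an independent log-normal factor, and hence a unique median.

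With $b_n$ as in the statement, convergence of medians gives $e^{\gamma(b_n-b'_n)}\to c'$ along the subsequence. Therefore $(\bX,e^{\gamma(X^{(n)}-b_n)}dx)$ converges in law to $(\bX,\mu_\gamma)$ along the subsequence, and hence along the whole sequence. The approximating measures are $\CF_\infty$-measurable, so the convergence is stable. For $\gamma\le\gc$ the limit is also $\CF_\infty$-measurable, so the convergence holds in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:max}]
Use the admissible functional $f_n(\phi)=\operatorname{ess\,sup}_x\CA_n(\phi(x+\cdot))$, and view $U_n=X^{(n)}-\E f_n(X)$ as a height function. By Theorem~\ref{th:conc}, the sequence $U_n$ is tight, and every limit point $(\bX,U)$ satisfies $\E e^{\lambda\max U}<\infty$ for $|\lambda|<\gc$. In particular $\max U>-\infty$. As in Step~2 above, $U$ is compatible. Proposition~\ref{pr:freezing} therefore applies, with a constant $c>0$.

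Changing $c$ amounts to shifting all heights by a constant. Choose $b_n$ so that the median of $\max\{u_i:x_i\in[0,1]^d\}$, for the process \eqref{eq:PPP}, is a median of $\sup_{[0,1]^d}X^{(n)}-b_n$. As in Step~4, $X^{(n)}-b_n$ converges stably to the height function whose points are given by \eqref{eq:PPP}. That function has no points on the boundaries of the cubes $Q_j$, so the suprema over these cubes converge as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:general}]
By \eqref{eq:consistent}, $Y^{(n)}-X^{(n)}\to R$ locally uniformly in $O$, almost surely. The convergences proved above are stable, so they hold jointly with $R$. It remains to note that adding $R(x_i)$ to each height $u_i$ replaces $\mu_{\gc}$ by $e^{\gc R}\mu_{\gc}$ in \eqref{eq:PPP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:geom}]
For (i), let $\rho$ be a smooth, compactly supported probability density. There are constants $a_k$ and a sequence $\delta_k\to0$ such that $a_ke^{\alpha\rho_{\delta_k}*X}dx\to\mu_\alpha$ almost surely. Indeed, convergence in probability is proved in \cite{Shamov,Berestycki} for $\alpha<\gc$ and in \cite{JSW,Lacoin} for $\alpha=\gc$; it also follows from Theorem~\ref{th:main}. Set
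\[
\CA_\eps(\phi)=\frac1\alpha\log\liminf_{k\to\infty}a_k\int_{B(0,\eps)}e^{\alpha\rho_{\delta_k}*\phi(x)}dx .
\]
This satisfies \ref{A1}--\ref{A3}, with radius $2\eps$. For $\phi=X(x+\cdot)$, the lower limit lies between the $\mu_\alpha$-masses of the open and closed balls of radius $\eps$ around $x$. Full support gives \ref{A4}, and the two masses agree for almost every $x$. The same holds for $Y$ and $\mu_\alpha^Y$.

For (ii), recall that Liouville first passage percolation is the metric $e^{\xi\rho_\delta*\phi}|dz|$, with $\rho_\delta$ a heat kernel. For the GFF, after deterministic rescaling, it converges to the LQG metric locally uniformly in probability \cite{DDDF,GM}. The limit is unchanged if $\rho_\delta$ is smoothly cut off at distance $\sqrt\delta$ \cite[Section~2.1]{DFGPS}. The resulting kernels are non-negative, with mass tending to $1$. Take a sequence $\delta_k$ along which the convergence is almost sure. Let $\xi\CA_\eps(\phi)$ be the logarithm of the lower limit of the rescaled distances from $0$ to $\partial B(0,\eps)$. Again \ref{A1}--\ref{A3} hold. Property \ref{A4} follows from \eqref{eq:consistent} and the fact that $\mathrm{d}_Y$ induces the Euclidean topology.

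In both cases Corollary~\ref{co:general} applies along every sequence $\eps\to0$, with constants given by medians. For $-V_\eps$, apply it to the field $-Y$ and the monotone regularisation $\phi\mapsto-\CA_\eps(-\phi)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition~\ref{pr:critical}}\label{sec:critical}

Let $Z$ be $\gc$-compatible, without atoms, and not almost surely zero. We truncate $Z$ so that it has a finite mean, and then show that the truncated measures, divided by their means, are uniformly integrable. Throughout this section, $r$ and $s$ are integers.

\subsection{Truncation}

For $a>0$, define
\[
D_t(x)=a+\gc t-X_t(x),\qquad \CB_t(x)=\{D_v(x)>0\text{ for all }v\le t\}.
\]
Let $\Omega_a$ be the event that $\CB_\infty(x)$ holds for all $x$. By \eqref{eq:barrier}, $\P(\Omega_a)\to1$ as $a\to\infty$. Fix $a$ so large that the measure $\bar Z=\one_{\CB_\infty}Z$ is not almost surely zero. Constants below may depend on $a$.

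By Lemma~\ref{lm:diffuse}, there is a sequence $\delta_s\to0$ with $\delta_s\ge2/\sqrt s$ such that $Z(\{D_s>\delta_ss\})\to0$ in probability. Recall that $Z^s=e^{-\gc X_s}Z$, and let
\[
\bar Z_s(dx)=\one_{\CB_s(x)}\,\one\{D_s(x)\le\delta_ss\}\,\one\bigl\{e^{\gc X_s(x)}Z^s(B(x,e^{-s}))\le1\bigr\}\,Z(dx).
\]
We also need the oscillations
\[
O_r(x)=\sup_{|x'-x|\le20e^{-r}}|X_r(x')-X_r(x)| .
\]

\begin{lemma}\label{lm:trunc}
$\bar Z_s\to\bar Z$ in total variation, in probability.
\end{lemma}

\begin{proof}
Only the last indicator needs attention. The quantity in it is at most $e^{\gc O_s(x)}Z(B(x,e^{-s}))$, and $\sup_xZ(B(x,e^{-s}))\to0$ because $Z$ has no atoms. It therefore suffices to show that $\E[Z(O_s)/Z(\T)]$ is bounded in $s$, with the convention $0/0=0$.

Let $W_j=X_j-X_{j-1}$ and $\omega_j(x)=e^{-j}\sup_{B(x,20e^{-j})}|\nabla W_j|$. Then $O_s\le20\sum_{j\le s}e^{j-s}\omega_j$. By scaling, the law of $(W_j(x),\omega_j(x))$ depends neither on $j$ nor on $x$. By \ref{C2}, the measure $e^{-\gc W_j}Z=e^{\gc X_{j-1}}Z^j$ is independent of $W_j$. Let $\pi$ be its normalisation to a probability measure. Jensen's inequality gives
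\[
\E\Bigl[\frac{Z(\omega_j)}{Z(\T)}\Bigr]=\E\Bigl[\frac{\pi(\omega_je^{\gc W_j})}{\pi(e^{\gc W_j})}\Bigr]\le\E\bigl[\pi(\omega_je^{\gc W_j})\,\pi(e^{-\gc W_j})\bigr]\le C .
\]
Summing over $j$ proves the claim.
\end{proof}

Next we compute conditional means. The stationary measure $\one\{Z^s(B(x,e^{-s}))\le v\}Z^s(dx)$ has a finite intensity, which is non-decreasing in $v$. By \ref{C2}, it follows that
\begin{equation}\label{eq:L}
\E[\bar Z_s(dx)\mid\CF_s]=\one_{\CB_s(x)}e^{\gc X_s(x)-ds}L_s(D_s(x))\,dx ,
\end{equation}
where the deterministic function $L_s$ is finite and non-decreasing on $(0,\delta_ss]$ and vanishes above $\delta_ss$.

Let $p_t(z,y)$ be the transition density of Brownian motion killed at $0$. Under the tilt $e^{\gc X_s(x)-ds}$, the process $(D_v(x))_{v\le s}$ is a Brownian motion started at $a$. Hence, for $r<s$,
\begin{equation}\label{eq:H}
\begin{gathered}
\E[\bar Z_s(dx)\mid\CF_r]=\one_{\CB_r(x)}e^{\gc X_r(x)-dr}H_{r,s}(D_r(x))\,dx,\\
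H_{r,s}(z)=\int_0^\infty p_{s-r}(z,y)L_s(y)\,dy .
\end{gathered}
\end{equation}
Write $c_s=H_{0,s}(a)=\E\bar Z_s(\T)/|\T|$. By Lemma~\ref{lm:trunc} and Fatou's lemma, $\liminf c_s>0$. Lemma~\ref{lm:kernel} gives, for $1\le r<s$ and $z>0$,
\begin{equation}\label{eq:Hbounds}
\frac{H_{r,s}(z)}{c_s}\le(1+r)^{3/2}\Bigl(1+\frac za\Bigr)e^{(z-a)^2/(2r)},\qquad \lim_{s\to\infty}\frac{H_{r,s}(z)}{c_s}=\frac za .
\end{equation}

\subsection{Uniform integrability}

\begin{lemma}\label{lm:UI}
The variables $\bar Z_s(\T)/c_s$, for $s$ large, are uniformly integrable.
\end{lemma}

\begin{proof}
Consider the probability measure
\[
\hat\P_s(d\omega,dx)=\frac{\bar Z_s(dx)\,\P(d\omega)}{c_s|\T|}.
\]
The claim is equivalent to the tightness of $\bar Z_s(\T)/c_s$ under $\hat\P_s$.

\textbf{Step 1:} \emph{The field near the marked point.}
By \eqref{eq:L}, under $\hat\P_s$ the variable $y=D_s(x)$ has density proportional to $p_s(a,y)L_s(y)$. Given $x$ and $y$, the path $(D_v(x))_{v\le s}$ is a three-dimensional Bessel bridge from $a$ to $y$. Given $x$ and this path, the field $(X_v)_{v\le s}$ has the same conditional law as under $\P$. Since $L_s$ is non-decreasing up to $2\sqrt s$,
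\begin{equation}\label{eq:endpoint}
\hat\P_s\bigl(y\le s^{9/20}\bigr)\le\frac{\int_0^{s^{9/20}}p_s(a,y)\,dy}{\int_{\sqrt s}^{2\sqrt s}p_s(a,y)\,dy}\le Cs^{-1/10}.
\end{equation}

We claim that every moment of $O_r(x)$ under $\hat\P_s$ is bounded uniformly in $1\le r\le s$. Write
\[
X_r(x')-X_r(x)=\int_0^r\bigl(\K(e^v(x'-x))-1\bigr)\,dX_v(x)+X_r^\perp(x').
\]
Computing covariances shows that, under $\P$, the field $X^\perp_r$ is independent of $(X_v(x))_{v\ge0}$. For $|x'-x|\le20e^{-r}$, the integrand and its derivative in $v$ are $O(e^{v-r})$. Integrating by parts on unit intervals, we bound the integral by
\[
C\sum_{j\le r}e^{j-r}\Bigl(1+\operatorname*{osc}_{v\in[j-1,j]}D_v(x)\Bigr).
\]
This has bounded moments under $\P$, and also under $\hat\P_s$ by Lemma~\ref{lm:bessel}. Under $\P$, the variable $O_r(x)\le20\sum_{j\le r}e^{j-r}\omega_j(x)$ has bounded moments, and hence so does $\sup_{|x'-x|\le20e^{-r}}|X_r^\perp(x')|$. The law of this supremum is the same under $\hat\P_s$. The claim follows.

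For $1\le r<s$, let $E_r(x)\in\CF_r$ be the event that
\begin{equation}\label{eq:good}
\tfrac12r^{1/10}-K\le D_r(x')\le\tfrac32\gc r+K\qquad\text{whenever }|x'-x|\le20e^{-r}.
\end{equation}
Let $E$ be the intersection of these events with $\{O_s(x)\le K\}$. By \eqref{eq:endpoint}, Lemma~\ref{lm:bessel}, the moment bounds on $O_r(x)$ and a union bound,
\begin{equation}\label{eq:goodprob}
\lim_{K\to\infty}\liminf_{s\to\infty}\hat\P_s(E)=1 .
\end{equation}

\textbf{Step 2:} \emph{The mass on $E$.}
We split $\T$ according to the distance from $x$.

Cover the closed ball of radius $4e^{1-s}$ around $x$ by a bounded number of its subsets of diameter less than $e^{-s}$. If one of them has positive $\bar Z_s$-mass, it contains a point $x'$ with $e^{\gc X_s(x')}Z^s(B(x',e^{-s}))\le1$. On $E$ its mass is then at most $e^{2\gc K}$. Since $\liminf c_s>0$, the ball has mass at most $C_Kc_s$.

For $1\le r<s$, let $S_r(x)=\{x':4e^{-r}<|x'-x|\le4e^{1-r}\}$, and let $S_0(x)=\{x':|x'-x|>4\}$. The restriction of $\bar Z_s$ to an open set is determined by $\CF_r$ and by the restriction of $(\bX^r,Z^r)$ to the $e^{-s}$-neighbourhood of that set. By \ref{C2} and \ref{C3}, the conditional second moment measure of $\bar Z_s$ given $\CF_r$ therefore factorises on $\{|x-x'|>4e^{-r}\}$. For $r=0$ this gives $\hat\E_s[\bar Z_s(S_0(x))]\le c_s|\T|$. For $r\ge1$ it gives, together with \eqref{eq:H} and $\gc^2=2d$,
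\begin{align*}
\hat\E_s\bigl[\one_{E_r(x)}\bar Z_s(S_r(x))\bigr]
&\le Ce^{-dr}\sup_ze^{\gc(a+\gc r-z)-dr}H_{r,s}(z)\\
&\le C\sup_ze^{-\gc z}H_{r,s}(z),
\end{align*}
where $z>0$ ranges over the interval in \eqref{eq:good}. On that interval, $(z-a)^2/(2r)\le\frac34\gc z+C_K$. By \eqref{eq:Hbounds}, the right-hand side is at most
\[
C_K\,c_s\,r^3\exp\bigl(-\gc r^{1/10}/8\bigr),
\]
which is summable in $r$.

Altogether, $\hat\E_s[\one_E\bar Z_s(\T)]\le C_Kc_s$. With \eqref{eq:goodprob}, this proves tightness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:critical}]
Suppose that $c_s\to\infty$ along a subsequence. Then $\bar Z_s(\T)/c_s\le Z(\T)/c_s\to0$, which is impossible for uniformly integrable variables with mean $|\T|$. So $c_s$ is bounded. By Lemmas~\ref{lm:trunc} and~\ref{lm:UI}, $\bar Z_s\to\bar Z$ in $L^1$, and $c_s$ converges to some $c>0$. Letting $s\to\infty$ in \eqref{eq:H} and using \eqref{eq:Hbounds}, we obtain
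\[
\E[\bar Z(dx)\mid\CF_r]=\frac ca\,\one_{\CB_r(x)}\bigl(a+\gc r-X_r(x)\bigr)e^{\gc X_r(x)-dr}dx .
\]
As $r\to\infty$, the left-hand side converges to $\bar Z$, because $Z$ is $\CF_\infty$-measurable by Lemma~\ref{lm:diffuse}. On $\Omega_a$ we have $\bar Z=Z$, and the right-hand side converges to $(c/a)\mu_{\gc}$ by Lemma~\ref{lm:known}.

Thus $Z$ is a constant multiple of $\mu_{\gc}$ on $\Omega_a$, for every large $a$. These events increase to an event of full probability and $\mu_{\gc}\ne0$, so the multiple does not depend on $a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Brownian motion above a barrier}\label{ap:BM}

Fix $a>0$. By the reflection principle, the transition density of Brownian motion killed at $0$ is
\[
p_t(z,y)=\frac{1}{\sqrt{2\pi t}}\,e^{-(y-z)^2/(2t)}\bigl(1-e^{-2zy/t}\bigr),\qquad y,z>0 .
\]

\begin{lemma}\label{lm:kernel}
For $1\le r\le s-1$ and $y,z>0$,
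\[
\frac{p_{s-r}(z,y)}{p_s(a,y)}\le(1+r)^{3/2}\Bigl(1+\frac za\Bigr)e^{(z-a)^2/(2r)} .
\]
If $r$ and $z$ are fixed and $\delta_s\to0$, this ratio tends to $z/a$ as $s\to\infty$, uniformly in $0<y\le\delta_ss$.
\end{lemma}

\begin{proof}
The bound follows from the three inequalities
\[
\frac{s}{s-r}\le1+r,\qquad \frac{1-e^{-v}}{1-e^{-w}}\le1\vee\frac vw,\qquad \frac{(y-a)^2}{s}\le\frac{(y-z)^2}{s-r}+\frac{(z-a)^2}{r}.
\]
In the stated limit, the ratio of the Gaussian factors tends to $1$ and the ratio of the last factors tends to $z/a$.
\end{proof}

\begin{lemma}\label{lm:bessel}
Let $D$ be a three-dimensional Bessel bridge from $a$ to $y\le s/2$ in time $s$, with $s$ large. The oscillation of $D$ on an interval of length one has moments of all orders, bounded uniformly in $s$, $y$ and the interval. If moreover $y\ge s^{9/20}$, then
\[
\P\bigl(D_r\notin[r^{1/10},\gc r]\bigr)\le Cr^{-21/20}\qquad(1\le r\le s-1).
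\]
\end{lemma}

\begin{proof}
The process $D$ is the norm of a Brownian bridge in $\R^3$ from a point of norm $a$ to a random point of norm $y$. We condition on that endpoint. The bridge then has drift at most $(a+y)/s$, which gives the first claim.

At time $r$, the bridge is Gaussian with variance $\sigma^2=r(s-r)/s$ in each coordinate. The norm of its mean lies between $ry/s-a$ and $a+r/2$. Since $\gc>1$, we get $\P(D_r>\gc r)\le Ce^{-cr}$.

If $r\le s/2$, the density is at most $Cr^{-3/2}$, so $\P(D_r<r^{1/10})\le Cr^{-6/5}$. If $r>s/2$, the mean is at distance at least $y/4$ from $B(0,r^{1/10})$. The density on this ball is then at most $C\sigma^{-3}e^{-y^2/(32\sigma^2)}\le Cy^{-3}$. Hence $\P(D_r<r^{1/10})\le Cs^{3/10-27/20}\le Cr^{-21/20}$.
\end{proof}

\section{Gaussian toolbox}\label{ap:gauss}

The following facts are standard; see \cite{Janson,Ledoux}.

\paragraph{Chaos expansion.}
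Let $Y_1,\dots,Y_T$ be independent continuous centred Gaussian fields on $\T$, with covariances $C_1,\dots,C_T$. A square integrable functional has an orthogonal decomposition $G=\sum_\bk G_\bk$, where $G_\bk$ lies in the tensor product of the Wiener chaoses of order $k_j$ of the fields $Y_j$. Conditioning on $Y_1,\dots,Y_J$ keeps exactly the components with $k_j=0$ for all $j>J$. The Ornstein--Uhlenbeck operator acting on $Y_j$ for time $\tau$ multiplies $G_\bk$ by $e^{-\tau k_j}$. It preserves positivity by Mehler's formula.

Suppose that $G$ is a smooth function, with bounded derivatives, of finitely many Fourier coefficients. Let $\partial_jG(x)$ be its gradient with respect to $Y_j$. Then, for $k_j\ge1$,
\begin{equation}\label{eq:malliavin}
k_j\,\E[G_\bk^2]=\iint C_j(x,y)\,\E\bigl[(\partial_jG(x))_{\bk-e_j}(\partial_jG(y))_{\bk-e_j}\bigr]\,dx\,dy .
\end{equation}

\paragraph{Hypercontractivity.}
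Let $\Pi$ be the projection onto the chaoses of total degree at most $k$, and let $q>2$. Then $\|\Pi h\|_q\le(q-1)^{k/2}\|h\|_2$. By H\"older's inequality and duality, for every event $E$,
\begin{equation}\label{eq:hyper}
\|\Pi(\one_Eh)\|_2^2\le(q-1)^k\,\P(E)^{1-2/q}\,\|h\|_2^2 .
\end{equation}

\paragraph{Concentration.}
If $F$ is a function of $X_t$ that is $1$-Lipschitz for the supremum norm, then
\begin{equation}\label{eq:conc}
\Var F\le t,\qquad \E e^{\lambda(F-\E F)}\le e^{\lambda^2t/2}\quad(\lambda\in\R).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
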